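\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\te}{\theta}

\begin{document}

\title[Complex conductivities in the plane]{Counterexamples to Landis' conjecture and to uniqueness in Calder\'on's problem for complex conductivities in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the planar operator $\di(\ga\gr)$ when the scalar coefficient $\ga$ is bounded, measurable, elliptic and complex-valued. We show that unique continuation fails for coefficients that are arbitrarily close to $1$ in $L^\infty$. After a smooth real potential is added, there are compactly supported solutions, so no form of Landis' conjecture survives. Our main result is that uniqueness fails in Calder\'on's problem with full boundary data. For every $\eps>0$, there is an infinite-dimensional family of uniformly elliptic scalar conductivities with $|\arg\ga|\le\eps$ that all have the same Dirichlet-to-Neumann map. For $\eps=0$, uniqueness holds by the theorem of Astala and P\"aiv\"arinta. The proofs combine a cascade of frequencies, a convex integration scheme that preserves two solutions at once, and a multiplier whose sources lie on a Cantor set.

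\medskip
\noindent{\bf Keywords:} Landis' conjecture; unique continuation; Calder\'on's problem; complex conductivity

\noindent{\bf Mathematics Subject Classification:} 35B60, 35R30, 35J15
\end{abstract}

\maketitle

\section{Introduction}

This article examines what remains of the planar theory of unique continuation when the leading coefficient is both rough and complex. In $\R^2\simeq\C$, consider
\begin{equation}\label{pde}
-\di(\ga\gr u)+Vu=0,
\end{equation}
where $V$ is bounded and $\ga$ is a measurable scalar function. For $0\le\eps<\pi/2$, we write $\ga\in\mathcal C_\eps$ if there is a $c>0$ such that
\[
|\arg\ga|\le\eps,\qquad c\le|\ga|\le c^{-1}\quad\text{a.e.}
\]
Such coefficients are uniformly elliptic. Solutions are understood weakly, in $H^1_{\rm loc}$. By Meyers' estimate for systems \cite[Chapter V]{Gi}, they belong to $W^{1,p}_{\rm loc}$ for some $p>2$, so they are continuous. Dot products are bilinear throughout.

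Landis' conjecture asks how fast a nonzero solution to \eqref{pde} can decay. For $\ga=1$, the critical rate is $\exp(-c|z|^{4/3})$ when $V$ is complex \cite{Me}, and $\exp(-c|z|\sqrt{\log|z|})$ when $V$ is real \cite{LMNN,KX}. Building on \cite{KSW}, Davey and Wang \cite{DW} proved Landis-type estimates for classes of equations whose leading coefficients are real and merely measurable. Their method reduces a real solution to a single Beltrami equation. The same reduction gives strong unique continuation for general real equations \cite{Al}, and it is the starting point for the solution of Calder\'on's problem in the plane \cite{AP}. We show that these conclusions, and not only their proofs, are lost when $\ga$ is allowed an arbitrarily small argument.

We begin with the local statement.

\begin{thm}\label{UCP}
For every $\eps>0$, there exist $N\in\mathbb N$ and $\ga$ with $\|\ga-1\|_{L^\infty}\le\eps$ such that $\di(\ga\gr u)=0$ has a solution in $\R^2$ that equals $z^N$ for $|z|\ge1$ and vanishes near the origin.
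\end{thm}

Its counterpart at infinity rules out every lower bound of Landis type.

\begin{thm}\label{Landis}
For every $\eps>0$, there exist $\ga$ with $\|\ga-1\|_{L^\infty}\le\eps$ and a real $V\in C^\infty_c(\R^2)$ with $|V|\le1$ such that \eqref{pde} has a nonzero, compactly supported solution.
\end{thm}

Now let $\Omega$ be a bounded Lipschitz domain. The Dirichlet-to-Neumann map of $\ga\in\mathcal C_\eps$ is defined by
\[
\langle\Lambda_\ga f,g\rangle=\int_\Omega\ga\gr u\cdot\gr v,\qquad f,g\in H^{1/2}(\del\Omega),
\]
where $u$ solves $\di(\ga\gr u)=0$ with trace $f$, and $v\in H^1(\Omega)$ has trace $g$. Calder\'on's problem \cite{Ca} asks whether $\Lambda_\ga$ determines $\ga$. Our main theorem gives a negative answer in the complex case.

\begin{thm}\label{Cald}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $0<\eps<\pi/2$. There exist $\ga\in\mathcal C_{\eps/2}$, equal to $1$ near $\del\Omega$, and an infinite-dimensional vector space $X$ of continuous functions with compact support in $\Omega$, such that
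\[
\Lambda_{\ga(1+w)^2}=\Lambda_\ga\qquad\text{for all } w\in X\text{ with }\|w\|_{L^\infty}\le\eps/8 .
\]
The conductivities $\ga(1+w)^2$ are distinct and belong to $\mathcal C_\eps$.
\end{thm}

If an arc of the boundary, however short, is inaccessible, then the conductivities can be taken close to $1$.

\begin{thm}\label{local}
Let $\Omega$ be the unit disk, let $\Sigma\subsetneq\del\Omega$ be a closed arc, and let $0<\eps<1$. There exist $\ga_1\ne\ga_2$ with $\|\ga_j-1\|_{L^\infty}\le\eps$ such that $\langle\Lambda_{\ga_1}f,g\rangle=\langle\Lambda_{\ga_2}f,g\rangle$ whenever $f$ and $g$ are supported in $\Sigma$.
\end{thm}

The condition on the argument in Theorem \ref{Cald} is sharp, since Astala and P\"aiv\"arinta \cite{AP} proved uniqueness in $\mathcal C_0$. Multiplying by $e^{2i\eps}$, with $\eps$ small, turns our examples into admittivities whose real and imaginary parts are both bounded above and below by positive constants. This is the class that models impedance tomography with alternating current. Some roughness is also necessary. For complex conductivities, uniqueness was proved by Francini \cite{Fr} for $W^{2,\infty}$ coefficients with small imaginary part, follows from Bukhgeim's method \cite{Bu} for smooth coefficients, and was extended to Lipschitz coefficients by Lakshtanov, Tejero and Vainberg \cite{LTV}. To our knowledge, the bounded measurable case was open. Likewise, Theorems \ref{UCP} and \ref{Landis} cannot hold with a real $\ga$ \cite{Al} or with a Lipschitz $\ga$ \cite{Car}. We point out that the contrast $\sup|\ga|/\inf|\ga|$ in Theorem \ref{Cald} depends on $\eps$. We do not decide whether full data determine a complex $\ga$ that is uniformly close to $1$.

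The main tool is a filter on a cylinder. This is a scalar conductivity that extinguishes a dipole field in a finite distance while transmitting a uniform current unchanged. We first build it with a matrix coefficient, by moving the dipole through the angular frequencies $1,2,4,\dots$. For real equations, Sturm's oscillation theory obstructs such a motion. However, a real string can have two nearly equal eigenvalues whose eigenfunctions have two and four zeros, and a small complex perturbation passes from one to the other. We then make the coefficient scalar without changing the Cauchy data of either field. Copies of the filter, arranged along a binary tree, force every solution to be constant on a Cantor set. A multiplier with sources on that set changes the conductivity but not the boundary measurements.

Several ingredients have antecedents. Frequency cascades go back to the real three-dimensional examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, and the phase modulation in Lemma \ref{paths}(b) is a device of Meshkov \cite{Me}. Unique continuation is known to fail for general planar elliptic systems with bounded coefficients \cite{IVV,Ro}; Theorem \ref{UCP} concerns one isotropic equation. Section \ref{S3} uses the classical lamination formulas \cite{Mil} and convex integration in the spirit of \cite{MS,AFS}. Daud\'e, Kamran and Nicoleau \cite{DKN} combined Miller's example with a multiplier to obtain anisotropic counterexamples with partial data, and Theorem \ref{local} follows their idea. The cloaking examples of \cite{GLU,ALP} are not uniformly elliptic. Finally, we recall the overall plan of a branching cell, a scalar replacement for finitely many fields, and a multiplier from an announced counterexample for real conductivities in dimension three \cite{OAI}. We cite that work from memory and use no statement from it. By \cite{AP}, the plan cannot be carried out with real coefficients in the plane.

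The paper is arranged as follows. Section \ref{S2} constructs the cascade, and Section \ref{S3} replaces matrix coefficients by scalar ones. Theorems \ref{UCP}, \ref{Landis} and \ref{local} are proved in Section \ref{S4}, and Theorem \ref{Cald} in Section \ref{S5}. The oscillatory lemma used in Section \ref{S3} is proved in Appendix \ref{App}.

\section{Slowly varying profiles}\label{S2}

Let $\T=\R/2\pi\mathbb Z$, and use coordinates $(\te,t)$ on the cylinder $Z=\T\times\R$. If $a$ is bounded and $\Phi\in C^2$ satisfies
\begin{equation}\label{string}
\Phi_{tt}+a\Phi_{\te\te}=0,
\end{equation}
then both $t$ and $\Phi_\te$ are weak solutions to $\di(A\gr u)=0$ with $A=\diag(a,1)$.

\begin{defn}
A \emph{profile} is a pair $(q,\phi)$ of smooth complex functions on $\T$ with $\re q>0$, $\phi\not\equiv0$ and $\phi''+q\phi=0$. A \emph{path} is a smooth family $(q_s,\phi_s,\mu_s)$, $s\in\R$, of profiles and numbers $\mu_s\ge1$, which is locally constant in $s$ outside a compact subset of $(0,1)$. Its \emph{coefficient} is $a_s=\mu_s^2/q_s$. We write $\mathfrak m_k=(k^2,e^{ik\te},k)$.
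\end{defn}

Finitely many smooth families with matching endpoints can be reparametrized to form one path. The nonzero solutions to $\phi''+k^2\phi=0$ form a connected set, so any two of them are joined by a path with coefficient $1$.

\begin{lem}\label{paths}
Let $0<\eta<1$.
\begin{enumerate}
\item[(a)] There is a path from $\mathfrak m_1$ to $\mathfrak m_2$ with $|\arg a_s|\le\eta$.
\item[(b)] For $N$ large, there is a path from $\mathfrak m_N$ to $\mathfrak m_{2N}$ with $|a_s-1|\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The choice of $\mu_s$ does not affect $\arg a_s$, so it suffices to join the two profiles with $|\arg q_s|\le\eta$. Fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int_0^1\rho=1$. Set $q=1+M\lambda^{-1}\rho(\te/\lambda)$, where $M$ is large and then $\lambda$ is small. Let $y_1,y_2$ solve $y''+qy=0$ with
\[
(y_1,y_1')(0)=(0,1),\qquad (y_2,y_2')(0)=(-1/M,0).
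\]
For fixed $M$, we have $y_j=y_j(0)+O(\lambda)$ on $[0,\lambda]$ and $y_j'(\lambda)=y_j'(0)-My_j(0)+O(\lambda)$. Beyond $\lambda$, we have $q=1$. Hence, as $\lambda\to0$,
\[
y_1\to\sin\te,\qquad y_2\to\sin\te-M^{-1}\cos\te\qquad\text{in } C^2([1/2,1]).
\]
Moreover, $y_1>0$ on $(0,1]$, while $y_2$ has exactly one zero in $[0,1]$, and it lies in $(0,1/2)$.

Let $\chi$ be a smooth cutoff that equals $1$ near $[0,1/2]$ and $0$ near $[1,\pi/2]$. On $[0,\pi/2]$, put $f_j=\chi y_j+(1-\chi)\sin\te$. Then $f_j''+p_jf_j=0$, where $p_j=q$ near $[0,1/2]$. On $[1/2,\pi/2]$, for suitable $M$ and $\lambda$, we have $f_j>0$ and $|p_j-1|\le\eta/4$. Reflect both functions evenly about $\pi/2$. About $0$, reflect $f_1$ oddly and $f_2$ evenly. This gives real profiles $(p_j,f_j)$ on $\T$.

Now consider
\[
\phi_s=f_1\cos s+if_2\sin s,\qquad 0\le s\le\pi/2 .
\]
Within distance $1/2$ of $\{0,\pi\}$, it solves $\phi_s''+q_s\phi_s=0$ with $q_s=p_1=p_2>0$. Elsewhere $|\phi_s|^2=f_1^2\cos^2s+f_2^2\sin^2s>0$, and $q_s=-\phi_s''/\phi_s$ satisfies $|q_s-1|\le\sqrt2\,\eta/4$. The two definitions of $q_s$ fit together smoothly. Thus $(p_1,f_1)$ is joined to $(p_2,if_2)$ with $|\arg q_s|\le\eta$.

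It remains to join these profiles to the standard ones. For $0\le\tau\le1$, consider the Sturm--Liouville problem
\[
-f''=E\,\big((1-\tau)p_j+\tau\big)f\quad\text{on }[0,\pi/2],\qquad f'(\pi/2)=0,
\]
with $f(0)=0$ if $j=1$, and $f'(0)=0$ if $j=2$. The eigenvalue whose eigenfunction has $j-1$ interior zeros is simple and positive, so the eigenpair depends smoothly on $\tau$. At $\tau=0$ it is $(1,f_j)$. At $\tau=1$ it is $(1,\sin\te)$ or $(4,\cos2\te)$, up to normalization. Reflection gives families of profiles with $q>0$. Multiplying by constants and moving within the two final eigenspaces completes the path.

(b) It suffices to join $\mathfrak m_k$ to $\mathfrak m_{k+1}$, for large $k$, with $q_s=k^2+O(k)$ and $k\le\mu_s\le k+1$. Fix a smooth real $2\pi$-periodic function $b$ with mean $1$ that vanishes on $[\pi-1,\pi+1]$. Define $\xi(\te)$ by $\xi(0)=0$ and
\[
\frac{d\te}{d\xi}=\frac1{2k}\Big(1-\frac{b(\xi)}{2k+1}\Big).
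\]
Then $\xi(\te+2\pi)=\xi(\te)+2\pi(2k+1)$. The function $\psi=\xi-k\te$ satisfies $\psi'=k+O(1)$ and $\psi''=O(k)$, and $\psi'=k$ wherever $b(\xi)=0$. Also,
\[
-(e^{-i\psi})''/e^{-i\psi}=(\psi')^2+i\psi''=k^2+O(k).
\]
Consider $\phi_s=(1-s)e^{ik\te}+se^{-i\psi}=e^{ik\te}(1-s+se^{-i\xi})$. Where $\xi$ is within distance $1$ of $\pi+2\pi\mathbb Z$, we have $\phi_s''+k^2\phi_s=0$. Elsewhere $|\phi_s|$ is bounded below by an absolute constant, so $-\phi_s''/\phi_s=k^2+O(k)$. Next, deform $\psi$ linearly to $(k+1)\te$. Finally, move within the eigenspace from $e^{-i(k+1)\te}$ to $e^{i(k+1)\te}$.
\end{proof}

The next lemma turns a path into an exact solution. The intermediate profiles are allowed to have zeros.

\begin{lem}\label{slow}
Consider a path for which $a_0=a_1=1$ and $\phi_0,\phi_1$ have no zeros. Let $\eta>0$. For all large $L$, there are smooth functions $a,\Phi$ on $Z$ that satisfy \eqref{string} and have the following properties.
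\begin{enumerate}
\item[(i)] Outside a compact subset of $\T\times(0,L)$, we have $a=1$ and $\Phi=E(t)\phi_{t/L}(\te)$, where $E(t)=\exp(-\int_0^t\mu_{\tau/L}\,d\tau)$.
\item[(ii)] $|a/a_{t/L}-1|\le\eta$.
\item[(iii)] $\Phi_{\te\te}$ has finitely many zeros on each circle $\T\times\{t\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q,\phi,\mu,a_*$ for the data of the path at $s=t/L$. All constants are independent of $L\ge1$. Define
\[
PF=E^{-1}\big(a_*^{-1}\del_t^2+\del_\te^2\big)(EF)=a_*^{-1}(\del_t-\mu)^2F+F_{\te\te}.
\]
The error $e=P\phi$ is supported in $\T\times(0,L)$ and is $O(1/L)$ in every $C^k$ norm. In particular, $\|e\|_{L^2}\le CL^{-1/2}$.

Let $O_\kappa=\{|\phi|<\kappa\}$. For small $\kappa$, its closure lies in $\T\times(0,L)$. Since $\phi_s$ and $\phi_s'$ have no common zero, compactness gives $|\phi_\te|\ge c$ on $O_\kappa$. There we also have $|\phi_{\te\te}|\le C\kappa$. It follows that each section of $O_\kappa$ at fixed $t$ consists of arcs of length at most $C\kappa$. Hence
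\[
\|\Psi\|_{L^2}\le C\kappa\|\Psi_\te\|_{L^2},\qquad\Psi\in H^1_0(O_\kappa).
\]
Since $\re a_*^{-1}\ge c$ and the lower order coefficients of $P$ are bounded, we may fix $\kappa$ so small that $-P$ is coercive on $H^1_0(O_\kappa)$, uniformly in $L$.

The Lax--Milgram theorem gives $\Psi\in H^1_0(O_\kappa)$ with $P\Psi=-e$ and $\|\Psi\|_{H^1}\le CL^{-1/2}$. The distance from $O_{\kappa/2}$ to the complement of $O_\kappa$ is bounded below. By interior regularity, $\Psi$ is smooth and $\|\Psi\|_{C^3(O_{\kappa/2})}\le CL^{-1/2}$. Let $\chi$ be a smooth function of $|\phi|^2$ that equals $1$ on $O_{\kappa/4}$ and is supported in $O_{\kappa/2}$. Set $F=\phi+\chi\Psi$. Then
\[
PF=0\text{ on }O_{\kappa/4},\qquad PF=O(L^{-1/2}),\qquad F_{\te\te}=-q\phi+O(L^{-1/2}).
\]
For large $L$, the function $|F_{\te\te}|$ is therefore bounded below outside $O_{\kappa/8}$. Define
\[
\Phi=EF,\qquad a=a_*\Big(1-\frac{PF}{F_{\te\te}}\Big),
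\]
where the quotient is set to zero on $O_{\kappa/4}$. This gives \eqref{string}, (i) and (ii). On $O_{\kappa/8}$, we have $F_{\te\te\te}=-q\phi_\te-q_\te\phi+O(L^{-1/2})\ne0$, provided that $\kappa$ was chosen small enough. This proves (iii).
\end{proof}

\begin{prop}\label{cascade}
Let $0<\eta<1$. There exist $N,T>0$, a function $a$ with $|a|^{\pm1}$ bounded, and a solution $\Phi\in C^2(Z)$ to \eqref{string} such that
\begin{itemize}
\item $a=1$ and $\Phi=e^{iN\te-Nt}$ near $\{t\le0\}$;
\item $a=1$ and $\Phi=0$ on $\{t\ge T\}$;
\item on $\{t<T\}$, both $a$ and $\Phi$ are smooth and $\Phi_{\te\te}\ne0$ a.e.
\end{itemize}
We may require either {\rm(a)} $N=1$ and $|\arg a|\le\eta$, or {\rm(b)} $|a-1|\le\eta$.
\end{prop}

\begin{proof}
Apply Lemmas \ref{paths} and \ref{slow} with a smaller $\eta$ and with $L\ge2$. We obtain $(a^0,\Phi^0)$ with $\Phi^0=e^{iN\te-Nt}$ near $t\le0$ and $\Phi^0=\beta e^{2iN\te-2N(t-L)}$ near $t\ge L$. Here $\beta=E(L)\le e^{-L}<1/4$. Put $t_n=2L(1-2^{-n})$ and $T=2L$. For $t_n\le t\le t_{n+1}$, define
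\[
\Phi=\beta^n\Phi^0\big(2^n\te,2^n(t-t_n)\big),\qquad a=a^0\big(2^n\te,2^n(t-t_n)\big).
\]
Consecutive pieces coincide near each $t_n$. The derivatives of $\Phi$ of order at most two are $O((4\beta)^n)$ on the $n$th piece, so the extension by zero is $C^2$.
\end{proof}

\section{Scalar coefficients}\label{S3}

Let $\E$ be the set of complex symmetric $2\times2$ matrices with positive definite real part. In this section, $O$ is a bounded open subset of $Z$, and we denote local orthonormal coordinates by $(x_1,x_2)$.

\begin{defn}
A \emph{pair} $(A,u)$ on $O$ consists of a measurable $A$ with values in a compact subset of $\E$, and of $u=(u_1,u_2)\in H^1(O;\C^2)$ with $\di(A\gr u_j)=0$. It is \emph{regular} if $A$ and $u$ are smooth and $\det\gr u\ne0$ on an open subset of full measure. By the values of a regular pair we mean those of $A$ on that subset. A pair $(A',u')$ \emph{replaces} $(A,u)$ if $u'-u\in H^1_0(O)$ and
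\[
\int_O(A'\gr u_j'-A\gr u_j)\cdot\gr\varphi=0\qquad\text{for all }\varphi\in C_c^\infty(Z),\ j=1,2.
\]
\end{defn}

If a pair is defined on a larger set, then replacing it inside $O$ gives another pair on that set. We will often use the following fact.

\smallskip
\noindent(R) \emph{If $(A_n,u^n)$ replace $(A,u)$, all $A_n$ take values in one compact subset of $\E$, and $A_n\to A'$ a.e., then $u^n\to u'$ in $H^1$ and $(A',u')$ replaces $(A,u)$.}
\smallskip

Indeed, let $u'$ solve the Dirichlet problem for $A'$ with $u'-u\in H^1_0(O)$. The energy estimate gives $\|\gr(u^n-u')\|_{L^2}\le C\|(A_n-A')\gr u'\|_{L^2}\to0$, and we pass to the limit in the definition. In particular, we may make replacements on countably many disjoint open subsets at once, as long as the new values stay in one compact subset of $\E$.

The goal of this section is the following result.

\begin{prop}\label{scalar}
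There are absolute constants $\eta_0,C>0$ with the following property. Let $0<\eta\le\eta_0$. Suppose that each value $M$ of a regular pair $(A,u)$ either satisfies $|M-I|\le\eta$, or equals $\diag(a,1)$ with $|\arg a|\le\eta$. Then $(A,u)$ is replaced by a pair $(\ga I,u')$ with $\ga\in\mathcal C_{C\sqrt\eta}$. If the first alternative always holds, then $|\ga-1|\le C\sqrt\eta$.
\end{prop}

For $M=(m_{jk})\in\E$, introduce the lamination coordinates
\[
\ell(M)=(\alpha,\beta,\nu)=\Big(\frac1{m_{11}},\ \frac{m_{12}}{m_{11}},\ \frac{\det M}{m_{11}}\Big).
\]
The map $\ell$ is a diffeomorphism of $\E$ onto an open subset of $\C^3$. We call $M$ a \emph{laminate} of $M_+$ and $M_-$ if, after a rotation of the coordinates,
\[
\ell(M_\pm)=\ell(M)\pm d,\qquad d=(d_1,0,d_3),\qquad \ell(M)+[-1,1]d\subset\ell(\E).
\]
Let $\mathcal T$ be open and relatively compact in $\E$. We say that $M$ \emph{reduces to} $\mathcal T$ if $M$ has a neighborhood such that every regular pair with values in that neighborhood, on any $O$, has a regular replacement with values in $\mathcal T$. The matrices that reduce to $\mathcal T$ form an open set containing $\mathcal T$.

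\begin{lem}\label{reduce}
{\rm(a)} If every value of a regular pair reduces to $\mathcal T$, then the pair has a regular replacement with values in $\mathcal T$.

{\rm(b)} A laminate of two matrices that reduce to $\mathcal T$ also reduces to $\mathcal T$.
\end{lem}

\begin{proof}
(a) By Vitali's covering theorem, almost all of $O$ is covered by disjoint squares, on each of which $A$ takes values in one of the neighborhoods from the definition. Replace the pair in each square and use (R).

(b) Choose an open ball $B$ centered at $\ell(M)$ so that all matrices in $\ell^{-1}(B\pm d)$ reduce to $\mathcal T$, and so that the open tube $\mathcal U=B+[-1,1]d$ is relatively compact in $\ell(\E)$. By (a), it suffices to replace any regular pair with $\ell(A)\in\mathcal U$ by a regular pair with $\ell(A')\in(B+d)\cup(B-d)$.

Let $x_0$ be a regular point. Since $B$ is open, there is a $\tau\in(-1,1)$ with $\ell(A(x_0))-\tau d\in B$. For every sufficiently small square $Q$ centered at $x_0$, the values of $\ell(A)-\tau d$ on $\overline Q$ form a compact subset of $B$. Choose a smooth periodic $h$ with mean zero such that $|\tau+h'|\le1$, with equality on finitely many intervals that fill $9/10$ of the period. Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ that equals $1$ on a square of area $\frac9{10}|Q|$. Lemma \ref{osc} in the appendix gives a smooth replacement on $Q$, with $\det\gr u'\ne0$, for which
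\[
\ell(A')=\big(\ell(A)-\tau d\big)+\big(\tau+\chi h'(nx_1)\big)d+O(1/n).
\]
For large $n$, we have $\ell(A')\in\mathcal U$ throughout $Q$. Moreover, $\ell(A')\in(B+d)\cup(B-d)$ on a finite union of closed rectangles of area at least $|Q|/2$.

We now iterate, starting from $F_0=\emptyset$. Suppose that the desired inclusion holds on a finite union $F_k$ of closed rectangles. By Vitali's theorem, finitely many disjoint squares as above, contained in the regular part of $O\setminus F_k$, cover half of the measure of $O\setminus F_k$. Make the replacement in each of them, and add the new rectangles to $F_k$. Then $|O\setminus F_{k+1}|\le\frac34|O\setminus F_k|$, and the pair is never changed again on $F_k$. By (R), the pairs converge to a replacement. It is regular, with the required values, on the union of the interiors of the $F_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scalar}]
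\emph{Step 1.} Let $|\arg a|\le\eta$ and $|a|\le1$. Put $g_\pm=1\pm\sqrt{1-a}$, with the principal square root. The average of $g_\pm$ is $1$, and the average of $1/g_\pm$ is $1/a$. Since $\re(1-a)\ge0$ and $|\im(1-a)|\le\eta$, we have $|\im\sqrt{1-a}|\le\sqrt\eta$. As $g_+g_-=a$, it follows that
\[
|\arg g_\pm|\le2\sqrt\eta,\qquad |a|/3\le|g_\pm|\le3 .
\]
Weighted arithmetic and harmonic means of $g_\pm$ have positive real part. Hence $\diag(a,1)$ is a laminate of $g_+I$ and $g_-I$. If $|a|>1$, apply this to $1/a$, rotate by $\pi/2$, and multiply by $a$.

By Lemma \ref{reduce}, we may therefore pass to a regular replacement $(A_0,u^0)$ such that
\[
|A_0-g_0I|<\delta_0|g_0|,\qquad\delta_0=2\eta,\qquad|\arg g_0|\le3\sqrt\eta ,
\]
with $|g_0|^{\pm1}$ bounded. By Vitali's theorem, $g_0$ may be taken constant on each of countably many disjoint squares that cover almost all of $O$. If $|A-I|\le\eta$ everywhere, we simply take $A_0=A$ and $g_0=1$.

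\emph{Step 2.} Let $\delta$ be small, $|\arg g|\le\pi/4$, and $|M-gI|<\delta|g|$. We claim that $M$ reduces to the set of matrices $M'$ for which
\begin{equation}\label{target}
|M'-g'I|<\tfrac14\delta|g'|\quad\text{for some $g'$ with }|g'/g-1|<C_0\sqrt\delta,
\end{equation}
where $C_0$ is absolute. All matrices below have the form $g(I+O(\sqrt\delta))$, so they belong to $\E$. The algebra is homogeneous, and we take $g=1$.

We have $\ell(M)=(\alpha,\beta,\nu)=(1,0,1)+O(\delta)$. Choose $e\in\C$ with
\[
e^2=1-\frac{1-\beta^2}{\alpha\nu}=O(\delta).
\]
Then $M$ is a laminate of the matrices $M_\pm$ given by $\ell(M_\pm)=(\alpha(1\pm e),\beta,\nu(1\mp e))$. The identity $\alpha\nu(1-e^2)+\beta^2=1$ says that each $M_\pm$ has equal diagonal entries. These entries are $1+O(\sqrt\delta)$, and the off-diagonal entries are $O(\delta)$. After a rotation by $\pi/4$, each $M_\pm$ is diagonal, and the ratio of its entries is $1+O(\delta)$. The same formula, now with $\beta=0$, exhibits it as a laminate of two scalar matrices of the form $(1+O(\sqrt\delta))I$. Lemma \ref{reduce}(b) proves the claim.

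\emph{Step 3.} Let $\delta_n=4^{-n}\delta_0$. On each square where $g_n$ is constant, apply Step 2 and Lemma \ref{reduce}(a). Then subdivide, up to a null set, into squares on which one $g'$ serves in \eqref{target}. This produces regular replacements $(A_n,u^n)$ with
\[
|A_n-g_nI|<\delta_n|g_n|,\qquad|g_{n+1}/g_n-1|<C_0\sqrt{\delta_n}.
\]
If $\eta_0$ is small, then $|\arg g_n|\le\pi/4$ at every stage, and $g_n$ converges in $L^\infty$ to a function $\ga$ with $|\ga/g_0-1|\le C\sqrt\eta$. Thus $A_n\to\ga I$ in $L^\infty$, and (R) completes the proof.
\end{proof}

\section{The proofs of Theorems \ref{UCP}, \ref{Landis} and \ref{local}}\label{S4}

We use repeatedly that $\di(\ga\gr u)=0$ is invariant under conformal and anticonformal changes of variables when $\ga$ is scalar.

\subsection{The proofs of Theorems \ref{UCP} and \ref{Landis}}
Take $a,\Phi$ from Proposition \ref{cascade}(b). The matrix $\diag(a,1)$ and the functions $t$ and $\Phi_\te/(iN)$ form a regular pair on $\T\times(0,T)$. Apply Proposition \ref{scalar} with $\eta$ small. We obtain $\ga$ with $|\ga-1|\le\eps$ and a solution $U$ on $Z$ such that
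\[
U=e^{iN\te-Nt}\ \text{ for }t\le0,\qquad U=0\ \text{ for }t\ge T.
\]
In both of these regions, $\ga=1$. The substitution $z=e^{i\te-t}$ proves Theorem \ref{UCP}.

For Theorem \ref{Landis}, substitute $z=\rho e^{i\te}$ with $\rho=e^t$. Then $U$ vanishes for large $\rho$ and equals $\rho^{-N}e^{iN\te}$ for $\rho\le1$. In the unit disk, replace it by $g(\rho)e^{iN\te}$, where $g>0$ is smooth, equals $\rho^N$ near $0$, and equals $\rho^{-N}$ for $\rho\ge1/2$. The new function solves \eqref{pde} with the potential
\[
V=\big(g''+\rho^{-1}g'-N^2\rho^{-2}g\big)/g
\]
in the unit disk and $V=0$ outside. This potential is real and belongs to $C_c^\infty$. A dilation makes $|V|\le1$. \qed

\subsection{The proof of Theorem \ref{local}}
If $u,m\in H^1_{\rm loc}$ are continuous and $m$ has no zeros, then the product rule gives
\begin{equation}\label{mult}
\int\ga m^2\,\gr\Big(\frac um\Big)\cdot\gr\varphi=\int\ga\gr u\cdot\gr(m\varphi)-\int\ga\gr m\cdot\gr(u\varphi),\qquad\varphi\in C_c^\infty .
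\end{equation}

Take the solution from Theorem \ref{UCP}, with $\eps/2$ in place of $\eps$. Consider the largest open disk about the origin on which it vanishes. Some boundary point of this disk belongs to the support of the solution. The boundary of a small disk about that point contains an arc near which the solution vanishes. After a M\"obius transformation, we have $\ga$ with $|\ga-1|\le\eps/2$ and a solution $w$ near $\overline\Omega$ that vanishes near $\Sigma$, but not identically in $\Omega$.

Put $m=1+\delta w$, $\ga_1=\ga$ and $\ga_2=\ga m^2$, with $\delta>0$ small. Let $u$ be the $\ga_1$-solution whose trace $f$ is supported in $\Sigma$. Since $\gr m\in L^p(\Omega)$ for some $p>2$, we have $u/m\in H^1(\Omega)$, and its trace is $f$. By \eqref{mult}, it is the $\ga_2$-solution with this trace. Every $g$ supported in $\Sigma$ has an extension supported in the region near $\Sigma$ where $m=1$. The two pairings are therefore equal. \qed

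\section{The proof of Theorem \ref{Cald}}\label{S5}

\subsection{The filter}
For $t>0$, let
\[
H_0(\te,t)=-2\log|1-e^{i\te-t}|=\sum_{k\ge1}\frac2ke^{-kt}\cos k\te .
\]

\begin{lem}\label{filter}
There exist $T_*>1$, a conductivity $\ga_*\in\mathcal C_{\eps/2}$ on $\{t>0\}$, and solutions $U_1,U_2$ to $\di(\ga_*\gr U)=0$ such that
\[
(\ga_*,U_1,U_2)=(1,t,H_0)\ \text{ for }t\le1,\qquad(\ga_*,U_1,U_2)=(1,t,0)\ \text{ for }t\ge T_* .
\]
\end{lem}

\begin{proof}
Fix $\eta\le\eta_0$ with $C\sqrt\eta\le\eps/2$. By Proposition \ref{scalar}, it suffices to find a matrix coefficient $A$, equal to $I$ outside $1<t<T_*$, and a solution $H$ with the behavior required of $U_2$, such that $(A,(t,H))$ is a regular pair on $\T\times(1,T_*)$ with the values allowed there. The determinant condition for this pair is $H_\te\ne0$.

We first remove the zeros of the leading mode. Let $\omega(t)$ be smooth, equal to $0$ for $t\le1$ and to a constant $\omega_0>0$ for $t\ge2$, with $0\le\omega'\le\eta/4$. Set
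\[
A=\begin{pmatrix}1-(\omega')^2&-i\omega'\\-i\omega'&1\end{pmatrix},\qquad H=\sum_{k\ge1}\frac2ke^{-kt}\cos k\big(\te+i\omega(t)\big).
\]
Then $|A-I|\le\eta$ and $\di(A\gr)=(\del_t-i\omega'\del_\te)^2+\del_\te^2$. Hence $t$ and $H$ are solutions. On each circle, $H_\te$ is real-analytic and not identically zero.

For $t\ge2$, we have $A=I$ and $H=\Phi_\te$, where
\[
\Phi=e^{-t}\phi_0+R,\qquad\phi_0=2\sin(\te+i\omega_0),
\]
and $R$ is harmonic and $O(e^{-2t})$ together with its derivatives. The function $\phi_0$ has no zeros. Cut off $R$ smoothly on an interval $[t_1,t_1+1]$ with $t_1$ large. There $|\Phi_{\te\te}|\ge ce^{-t}$, so \eqref{string} holds with $a=-\Phi_{tt}/\Phi_{\te\te}=1+O(e^{-t_1})$. We use $A=\diag(a,1)$ and $H=\Phi_\te$ from now on.

Next, apply Lemma \ref{slow} to a path with coefficient $1$ from $(1,\phi_0,1)$ to $\mathfrak m_1$. This turns $\Phi$ into a nonzero multiple of $e^{i\te-t}$. Finally, attach a translate of the corresponding multiple of the solution from Proposition \ref{cascade}(a), and let $T_*$ be the time at which it becomes zero.
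\end{proof}

\subsection{The branching cell}
At the points $0$, $1$ and $\infty$, use the local coordinates $\zeta=z$, $\zeta=1-z$ and $\zeta=1/z$, respectively. Write $\zeta=e^{i\te-t}$. The three regions $\{|\zeta|<1/e\}$ are disjoint. Define $\ga_P=\ga_*$ in each of them, and $\ga_P=1$ elsewhere.

Outside these regions, put $W_0=\log|z|$ and $W_1=\log|z-1|$. Inside, put
\[
(W_0,W_1)=\begin{cases}
(-U_1,\,-U_2/2)&\text{near }0,\\
(-U_2/2,\,-U_1)&\text{near }1,\\
(U_1,\,U_1-U_2/2)&\text{near }\infty.
\end{cases}
\]
These formulas agree with the previous ones for $t\le1$. Thus $W_0$ and $W_1$ solve $\di(\ga_P\gr W)=0$ in $\C\setminus\{0,1\}$.

Fix $0<r<e^{-T_*}$ and define
\[
D=\{|z|<1/r\},\qquad P=\overline D\setminus\big(\{|z|<r\}\cup\{|z-1|<r\}\big).
\]
We have $\ga_P=1$ near $\del P$, and
\begin{equation}\label{ends}
(W_0,W_1)=\begin{cases}
(\log|z|,\,0)&\text{near }|z|=r,\\
(0,\,\log|z-1|)&\text{near }|z-1|=r,\\
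(\log|z|,\,\log|z|)&\text{near }|z|=1/r.
\end{cases}
\end{equation}

The similarities $S_0(z)=r^2z$ and $S_1(z)=1+r^2z$ map $D$ onto the two holes of $P$. For a finite word $\mathbf i$ in $\{0,1\}$, of length $|\mathbf i|\ge0$, let $S_{\mathbf i}$ be the corresponding composition. The cells $S_{\mathbf i}(P)$ tile $\overline D\setminus K$, where
\[
K=\bigcap_{n}\ \bigcup_{|\mathbf i|=n}S_{\mathbf i}(\overline D)
\]
is a Cantor set of measure zero. Define $\ga=\ga_P\circ S_{\mathbf i}^{-1}$ on $S_{\mathbf i}(P)$, and $\ga=1$ outside $D$. Then $\ga\in\mathcal C_{\eps/2}$, and $\ga=1$ near each circle $S_{\mathbf i}(\del D)$. After applying a similarity to $\Omega$, we may assume that $\overline D\subset\Omega$.

\begin{lem}\label{const}
Every solution to $\di(\ga\gr u)=0$ in $\Omega$ is constant on $K$.
\end{lem}

\begin{proof}
Near $\del P$, the function $u$ is harmonic. Its flux through each of the three boundary circles is zero, since it solves the equation in the enclosed disk. Green's identity gives
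\[
\int_{\del P}u\,\del_nW_j=\int_P\ga\gr u\cdot\gr W_j=\int_{\del P}W_j\,\del_nu=0,
\]
where we used that $W_j$ is constant on each circle. By \eqref{ends}, this says that the mean of $u$ over $\del D$ equals its mean over $S_j(\del D)$, for $j=0,1$. The same argument applies in every cell. Hence the means of $u$ over all of the circles $S_{\mathbf i}(\del D)$ are equal. Each point of $K$ is a limit of such circles, and $u$ is continuous.
\end{proof}

\subsection{The multipliers}
\begin{lem}\label{dipole}
There is an infinite-dimensional space $X$ of continuous functions $w\in H^1(\R^2)$, with compact support in $D$, that satisfy $\di(\ga\gr w)=0$ in $\R^2\setminus K$.
\end{lem}

\begin{proof}
Let $\alpha=\log(1/r)$ and $W=(W_0+W_1)/2$. Define $G=0$ on $K$ and
\[
G=2^{-|\mathbf i|}\,(W+2\alpha)\circ S_{\mathbf i}^{-1}\quad\text{on }S_{\mathbf i}(P).
\]
Near the circle $|z-j|=r$, for $j=0,1$, the formula on $P$ and the formula on $S_j(P)$ both give $\frac12\log|z-j|+2\alpha$, by \eqref{ends}. By self-similarity, the definitions match in the same way at every level. Hence $G$ solves the equation in $D\setminus K$. It is continuous because $W$ is bounded on $P$. By the scale invariance of the Dirichlet integral,
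\[
\int_{D\setminus K}|\gr G|^2=\sum_{n\ge0}2^n4^{-n}\int_P|\gr W|^2<\infty .
\]
Replace $G$ in each disk of level $n$ by its constant value on the boundary of that disk. The resulting functions are bounded in $H^1(D)$ and converge uniformly to $G$. Thus $G\in H^1(D)$.

Now define
\[
w_*=\begin{cases}
0&\text{outside }D,\\
W_0-W_1&\text{on }P,\\
G\circ S_0^{-1}-4\alpha&\text{on }S_0(D),\\
4\alpha-G\circ S_1^{-1}&\text{on }S_1(D).
\end{cases}
\]
By \eqref{ends}, these formulas agree near the three circles. They give $0$, $\log|z|$ and $-\log|z-1|$, respectively. So $w_*$ has the stated properties, and it is not identically zero on $P$.

The functions $w_*\circ S_{\mathbf i}^{-1}$ have the same properties. They are linearly independent: in a finite linear combination, a term with a shortest word $\mathbf i$ is the only one that contributes on $S_{\mathbf i}(P)$. Let $X$ be their span.
\end{proof}

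\subsection{Conclusion of the proof}
Let $w\in X$ with $\|w\|_{L^\infty}\le\eps/8$, and put $m=1+w$. Then $|\arg m^2|\le\eps/2$, so $\ga m^2\in\mathcal C_\eps$. Since $\re m>0$, the conductivity $\ga m^2$ determines $w$.

Given $f\in H^{1/2}(\del\Omega)$, let $u$ be the $\ga$-solution with trace $f$. By Lemma \ref{const}, $u$ equals a constant $c$ on $K$. Define
\[
\tilde u=c+\frac{u-c}{m}.
\]
Since $u$ is bounded on $\overline D$, we have $\tilde u\in H^1(\Omega)$. Also, $\tilde u=u$ outside $D$. For $\varphi\in C_c^\infty(\Omega)$, identity \eqref{mult} gives
\[
\int_\Omega\ga m^2\gr\tilde u\cdot\gr\varphi=\int_\Omega\ga\gr u\cdot\gr(m\varphi)-\int_\Omega\ga\gr w\cdot\gr\big((u-c)\varphi\big).
\]
The first integral on the right vanishes because $m\varphi\in H^1_0(\Omega)$. The function $(u-c)\varphi\in H^1(\Omega)$ is continuous, has compact support, and vanishes on $K$. Truncating its real and imaginary parts shows that it belongs to $H^1_0(\Omega\setminus K)$. The second integral therefore vanishes by Lemma \ref{dipole}.

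Thus $\tilde u$ is the $\ga m^2$-solution with trace $f$. Outside $D$, the two solutions coincide and so do the two conductivities. Every $g\in H^{1/2}(\del\Omega)$ has an extension that vanishes on $D$. We conclude that $\Lambda_{\ga m^2}f=\Lambda_\ga f$, which proves Theorem \ref{Cald}. \qed

\appendix
\section{An oscillatory replacement}\label{App}

Here we insert one layer of oscillations into a pair. The delicate point is to keep the coefficient exactly symmetric.

\begin{lem}\label{osc}
Let $Q$ be an open square with sides parallel to the axes. Let $(A,u)$ be a pair that is smooth near $\overline Q$, with $\det\gr u\ne0$ there. Let $d=(d_1,0,d_3)$, let $\chi\in C_c^\infty(Q)$, and let $h$ be a smooth periodic function with mean zero. Assume that $\ell(A(x))+\chi(x)h'(y)d\in\ell(\E)$ for all $x\in\overline Q$ and $y\in\R$. Then for large $n$, there is a smooth pair $(A',u')$, equal to $(A,u)$ near $\del Q$, such that $\det\gr u'\ne0$ and, uniformly on $Q$,
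\[
\ell(A')=\ell(A)+\chi\,h'(nx_1)\,d+O(1/n).
\]
In particular, $(A',u')$ replaces $(A,u)$ on $Q$.
\end{lem}

\begin{proof}
Write $\gr^\perp=(\del_2,-\del_1)$ and $\{f,g\}=\gr f\cdot\gr^\perp g$. Choose stream functions $v=(v_1,v_2)$ with $A\gr u_j=\gr^\perp v_j$. In terms of $\ell(A)=(\alpha,\beta,\nu)$, this relation reads
\begin{equation}\label{system}
\del_1u=\alpha\,\del_2v-\beta\,\del_2u,\qquad-\del_1v=\beta\,\del_2v+\nu\,\del_2u .
\end{equation}
Because $\gr u_1$ and $\gr u_2$ are independent, the symmetry of $A$ is equivalent to $\{u_1,v_2\}=\{u_2,v_1\}$.

Below, $h$ and its derivatives are evaluated at $nx_1$. Set
\[
u'=u+n^{-1}h\,\chi d_1\,\del_2v,\qquad\tilde v=v-n^{-1}h\,\chi d_3\,\del_2u .
\]
Up to errors of size $O(1/n)$, the functions $(u',\tilde v)$ satisfy \eqref{system} with $\alpha+\chi h'd_1$ and $\nu+\chi h'd_3$ in place of $\alpha$ and $\nu$. Moreover,
\[
\det\gr u'=\frac{\alpha+\chi h'd_1}{\alpha}\det\gr u+O(1/n).
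\]
So $|\det\gr u'|$ is bounded below for large $n$.

Consider the symmetry defect $\sigma=\{u_1',\tilde v_2\}-\{u_2',\tilde v_1\}$. When we expand it, the terms of order one that contain $h'$ are
\[
\chi h'\big[d_1(\del_2v_1\del_2v_2-\del_2v_2\del_2v_1)+d_3(\del_2u_2\del_2u_1-\del_2u_1\del_2u_2)\big]=0 .
\]
Hence
\[
\sigma=n^{-1}(h\sigma_1+hh'\sigma_2)+n^{-2}h^2\sigma_3,
\]
where the $\sigma_k\in C_c^\infty(Q)$ do not depend on $n$. We also have $\int_Q\sigma=0$, since Jacobians are null Lagrangians and $(u',\tilde v)=(u,v)$ near $\del Q$.

We claim that $\sigma=\di R$ for some $R\in C_c^\infty(Q;\C^2)$ with
\begin{equation}\label{R}
R=O(n^{-2}),\qquad\gr R=O(n^{-1}).
\end{equation}
Let $h_1$ be a periodic primitive of $h$, also evaluated at $nx_1$. The field $R^0=n^{-2}(h_1\sigma_1+\frac12h^2\sigma_2,\,0)$ obeys \eqref{R}. The remainder $f=\sigma-\di R^0$ obeys the same two bounds and has integral zero. Put $F(x_2)=\int f(y,x_2)\,dy$. Fix a smooth function $b(x_1)$ with integral $1$, compactly supported in the projection of $Q$. Then
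\[
R^1=\Big(\int_{-\infty}^{x_1}\big(f(y,x_2)-b(y)F(x_2)\big)\,dy,\ \ b(x_1)\int_{-\infty}^{x_2}F(y)\,dy\Big)
\]
has compact support in $Q$, has divergence $f$, and obeys \eqref{R}. Take $R=R^0+R^1$.

Since $\gr u_1'$ and $\gr u_2'$ are independent, the pointwise linear system
\[
g_2\gr^\perp u_1'-g_1\gr^\perp u_2'=R
\]
defines $g_1,g_2\in C_c^\infty(Q)$. As $\gr u'=O(1)$ and $\gr^2u'=O(n)$, the bounds \eqref{R} give $\gr g_j=O(1/n)$. Taking the divergence of the system gives $\{u_1',g_2\}-\{u_2',g_1\}=-\sigma$. Thus $v'=\tilde v+g$ satisfies $\{u_1',v_2'\}=\{u_2',v_1'\}$.

Define $A'$ by $A'\gr u_j'=\gr^\perp v_j'$ for $j=1,2$. It is smooth and symmetric, it equals $A$ near $\del Q$, and $\di(A'\gr u_j')=0$. By the approximate form of \eqref{system} and the lower bound on $|\det\gr u'|$, it differs from $\ell^{-1}(\ell(A)+\chi h'd)$ by $O(1/n)$. In particular, it takes values in a compact subset of $\E$ when $n$ is large.
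\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, \emph{J. Math. Anal. Appl.} 386 (2012), 669--676.
\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi, Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 7 (2008), 1--50.
\bibitem{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, The borderlands of invisibility and visibility in Calder\'on's inverse problem, \emph{Anal. PDE} 9 (2016), 43--98.
\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math.} 163 (2006), 265--299.
\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008), 19--33.
\bibitem{Ca} A. P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Rio de Janeiro, 1980, 65--73.
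\bibitem{Car} T. Carleman, Sur un probl\`eme d'unicit\'e pour les syst\`emes d'\'equations aux d\'eriv\'ees partielles \`a deux variables ind\'ependantes, \emph{Ark. Mat. Astr. Fys.} 26B (1939), no. 17.
\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, On nonuniqueness for the anisotropic Calder\'on problem with partial data, \emph{Forum Math. Sigma} 8 (2020), e7.
\bibitem{DW} B. Davey and J.-N. Wang, Landis' conjecture for general second order elliptic equations with singular lower order terms in the plane, \emph{J. Differential Equations} 268 (2020), 977--1042.
\bibitem{Fr} E. Francini, Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map, \emph{Inverse Problems} 16 (2000), 107--119.
\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.
\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, On nonuniqueness for Calder\'on's inverse problem, \emph{Math. Res. Lett.} 10 (2003), 685--693.
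\bibitem{IVV} T. Iwaniec, G. Verchota and A. Vogel, The failure of rank-one connections, \emph{Arch. Ration. Mech. Anal.} 163 (2002), 125--169.
\bibitem{KSW} C. Kenig, L. Silvestre and J.-N. Wang, On Landis' conjecture in the plane, \emph{Comm. Partial Differential Equations} 40 (2015), 766--789.
\bibitem{KX} I. Kukavica and Q. Xu, The sharp logarithmic loss in vanishing order for real planar Schr\"odinger equations, arXiv:2611.33801.
\bibitem{LTV} E. Lakshtanov, J. Tejero and B. Vainberg, Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane, \emph{SIAM J. Math. Anal.} 49 (2017), 3766--3775.
\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, The Landis conjecture on exponential decay, \emph{Invent. Math.} (2025).
\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, \emph{Math. USSR-Sb.} 72 (1992), 343--361.
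\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, \emph{Arch. Rational Mech. Anal.} 54 (1974), 105--117.
\bibitem{Mil} G. W. Milton, \emph{The Theory of Composites}, Cambridge University Press, 2002.
\bibitem{MS} S. M\"uller and V. \v Sver\'ak, Convex integration with constraints and applications to phase transitions and partial differential equations, \emph{J. Eur. Math. Soc.} 1 (1999), 393--422.
\bibitem{OAI} OpenAI, preprint on nonuniqueness for bounded measurable scalar conductivities in three dimensions, 2026 (cited from memory).
\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci.} 11 (1963), 95--100.
\bibitem{Ro} J.-P. Rosay, Uniqueness in rough almost complex structures, and differential inequalities, \emph{Ann. Inst. Fourier} 60 (2010), 2261--2273.
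\end{thebibliography}

\end{document}
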